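\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Unions, Negative Type, and Cotype]{Unions of Metric Spaces, Negative Type, and Cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a metric space of negative type that admits no bi-Lipschitz embedding into any Banach space of finite cotype. Thus the Goemans--Linial conjecture remains false when $L^1$ is replaced by any Banach space, apart from those which uniformly contain all finite metric spaces. The same space is a union of two subsets, each of which embeds into $L^1$. For $1<p<\infty$ with $p\neq2$, we also construct a union of two $L^p$-embeddable sets that embeds into no Banach space of nontrivial type. In particular, embeddability into a superreflexive space is not preserved by finite unions. The proofs turn an embedding of a union into an approximate solution of a Lipschitz extension problem.
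\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns two kinds of metric spaces that are close to being subsets of $L^p$: unions of two such subsets, and metrics of negative type (definitions are collected in Section \ref{S:prelims}). For both kinds it has been asked whether they embed into $L^p$ itself. We allow the target to range over all Banach spaces of finite cotype, or of nontrivial type, and show that even then an embedding need not exist. Throughout, \emph{embedding} means bi-Lipschitz embedding.

All of our examples come from one construction. Given a map $F$ from a metric space $A$ into $\Z^n$ that is Lipschitz at large scales, we join two copies of $A\times\Z^n$ along the shear determined by $F$. An embedding of this union into a Banach space $Z$ produces a linear image of $F$ in $Z$ that is uniformly close to a Lipschitz map (Proposition \ref{P:linearization}). We then exhibit maps $F$ for which this is incompatible with the type or the cotype of $Z$. A separate Fourier analytic argument shows that, in the $L^1$ example, the union is equivalent to a metric of negative type once the two copies are placed far enough apart.

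We now state the results and compare them with earlier work.

\subsection{Results on Unions}

Suppose $X=X_0\cup X_1$ is a metric space. If both pieces embed into finite-dimensional Euclidean spaces, then so does $X$, by Lang and Plaut \cite{LP01}. Makarychev and Makarychev \cite{MM16} proved the same for Hilbert space, using Kirszbraun's extension theorem. Mendel and Naor \cite{MN13} asked whether it holds for $L^1$, and the question for $L^p$ is discussed in \cite{MM16} and \cite[Problem 1.9]{OR22}. Naor and Rabani \cite{NR17} proposed a twisted union of hypercubes as a possible counterexample for $L^1$. Ostrovskii and Randrianantoanina \cite{OR22} showed that this candidate does embed into $L^1$. They also extended to every $L^p$ the lower bound of $3$ on the distortion of a union found in \cite{MM16}.

A counterexample for $L^1$ would leave open the possibility that unions always embed into some larger space that shares the basic geometry of $L^1$. Our first theorem rules this out.

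\begin{thm}\label{T:L1}
There exists a countable metric space $X=X_0\cup X_1$ such that $X_0$ and $X_1$ embed into $L^1$, while $X$ does not embed into any Banach space of finite cotype.
\end{thm}

This is the strongest failure that finite subsets can witness, since a Banach space without finite cotype contains every finite metric space with distortion at most $2$. For $p>1$ we obtain the following.

\begin{thm}\label{T:Lp}
Let $1<p<\infty$ and $p\neq2$. There exists a countable metric space $X=X_0\cup X_1$ such that $X_0$ and $X_1$ embed into $L^p$, while $X$ does not embed into any Banach space of nontrivial type.
\end{thm}

These theorems answer the general union question \cite[Question 1.1]{OR22} for several standard classes of targets.

\begin{corollary}
None of the following properties of a metric space is preserved by unions of two subsets: embedding into some UMD space, into some superreflexive space, into some space of nontrivial type, or into some space of finite cotype.
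\end{corollary}

Indeed, $L^p$ belongs to the first two classes when $1<p<\infty$, and both classes are contained in the third. We do not decide whether nontrivial type can be replaced by finite cotype in Theorem \ref{T:Lp}.

\subsection{Results on Metrics of Negative Type}

A metric $d$ has \emph{negative type} if $\sqrt d$ is isometric to a subset of Hilbert space. Every subset of $L^1$ has negative type. The Goemans--Linial conjecture \cite{Goe97,Lin02} asserted the converse up to bounded distortion. It was disproved by Khot and Vishnoi \cite{KV15}, and the Heisenberg group provides a second counterexample \cite{LN06,CK10,NY18}. These proofs of non-embeddability use the representation of $L^1$ metrics by cuts, which has no counterpart in a general space of finite cotype. We show that no such space can take the place of $L^1$ in the conjecture.

\begin{thm}\label{T:negative}
There exists a countable metric space of negative type that does not embed into any Banach space of finite cotype. It can be chosen to be a union of two subsets that embed into $L^1$.
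\end{thm}

Theorem \ref{T:negative} is not a formal consequence of Theorem \ref{T:L1}. By \cite{MM16}, the square root of the metric on any union of two $L^1$-embeddable sets embeds into Hilbert space. However, Lee and Moharrami \cite{LM10} showed that this property does not imply equivalence to a metric of negative type.

As a consequence, we obtain two metric descriptions of cotype.

\begin{corollary}\label{C:characterization}
For a Banach space $Z$, the following are equivalent.
\begin{enumerate}[(i)]
\item $Z$ does not have finite cotype.
\item The finite metric spaces of negative type embed into $Z$ with uniformly bounded distortion.
\item For each $C<\infty$, the finite metric spaces that are unions of two subsets of $L^1$-distortion at most $C$ embed into $Z$ with uniformly bounded distortion.
\end{enumerate}
\end{corollary}

Section \ref{S:prelims} fixes notation and lists the classical results that we use. Section \ref{S:shear} contains the construction and the linearization argument. Theorems \ref{T:Lp} and \ref{T:L1} are proved in Section \ref{S:unions}. Theorem \ref{T:negative} and Corollary \ref{C:characterization} are proved in Section \ref{S:negative}.

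\section{Preliminaries}\label{S:prelims}

Banach spaces are real. We write $[N]=\{1,\dots,N\}$. The $\ell^q$ norm on $\R^n$ is $|\cdot|_q$, and $e_1,\dots,e_n$ is the standard basis.

\subsection{Embeddings, Type, and Cotype}

A metric space $(X,d)$ embeds into a Banach space $Z$ with \emph{distortion} at most $D$ if there is a map $\Phi:X\to Z$ such that
\begin{equation}\label{E:distortion}
d(x,x')\leq\|\Phi(x)-\Phi(x')\|\leq D\,d(x,x')\qquad(x,x'\in X).
\end{equation}
Recall that $\ell^2$ and $\ell^p$ are isometric to subspaces of $L^p=L^p([0,1])$ for $1\leq p<\infty$.

Let $\xi$ be uniformly distributed on $\{\pm1\}^n$. The space $Z$ has \emph{cotype} $r\in[2,\infty)$ with constant $C\geq1$ if, for all $n$ and all $z_1,\dots,z_n\in Z$,
\[
\Big(\sum_j\|z_j\|^r\Big)^{1/r}\leq C\Big(\E\Big\|\sum_j\xi_jz_j\Big\|^2\Big)^{1/2}.
\]
By H\"older's inequality, this implies
\begin{equation}\label{E:cotype}
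\frac1n\sum_j\|z_j\|\leq Cn^{-1/r}\Big(\E\Big\|\sum_j\xi_jz_j\Big\|^2\Big)^{1/2}.
\end{equation}
The space has \emph{finite cotype} if it has cotype $r$ for some $r<\infty$. It has \emph{nontrivial type} if $(\E\|\sum_j\xi_jz_j\|^2)^{1/2}\leq C(\sum_j\|z_j\|^t)^{1/t}$ for some fixed $t>1$ and $C<\infty$.

\begin{lemma}\label{L:facts}
Let $Z$ be a Banach space.
\begin{enumerate}[(i)]
\item If $Z$ does not have finite cotype, then it contains $2$-isomorphic copies of $\ell^\infty_n$ for all $n$. If $Z$ has nontrivial type, then it has finite cotype \cite{MP76}.
\item If $Z$ has nontrivial type, then it is $K$-convex \cite{Pis82}. That is, there exists $K<\infty$ such that, for all $n$ and all $G:\{\pm1\}^n\to Z$, the vectors $\widehat G(j):=\E[\xi_jG(\xi)]$ satisfy
\[
\E\Big\|\sum_j\xi_j\widehat G(j)\Big\|^2\leq K^2\,\E\|G(\xi)\|^2.
\]
\end{enumerate}
\end{lemma}

\subsection{Negative Definite Kernels}

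A function $\kappa:X\times X\to[0,\infty)$ is a \emph{negative definite kernel} if $\kappa(x,x')=\|g(x)-g(x')\|^2$ for some map $g$ from $X$ to a Hilbert space. A metric of negative type is thus a metric that is also a negative definite kernel. Such kernels are closed under sums, integrals against positive measures, and pullbacks. Examples include the $\ell^1$ and $\ell^2$ distances, the square of the $\ell^2$ distance, and the discrete metric.

By Schoenberg's theorem \cite{Sch38}, if $\kappa$ is negative definite, then $e^{-\kappa}$ is the Gram kernel of a family of unit vectors. In particular, $1-e^{-\kappa}$ is negative definite.

For $w>0$ and $t\geq0$, we define
\[
\psi_w(t):=\sqrt{w^2+t^2}-w.
\]
Note that $0\leq\psi_w'\leq1$, that $0\leq\psi_w''\leq1/w$, and that $\max\{0,t-w\}\leq\psi_w(t)\leq t$.

\begin{lemma}\label{L:psi}
The kernel $\psi_w(|u-u'|_2)$ is negative definite on $\R^n$. Moreover, for $s,t\geq0$,
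\begin{equation}\label{E:defect}
\psi_w(s+t)\leq\psi_w(s)+\psi_w(t)+\frac{\min\{s,w\}\min\{t,w\}}{w}.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from Schoenberg's theorem and the identity
\[
\psi_w(t)=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-\lambda t^2})e^{-\lambda w^2}\lambda^{-3/2}\,d\lambda.
\]
If $s,t\leq w$, then \eqref{E:defect} follows from $\psi_w''\leq1/w$. If $s\geq w$, it follows from
\[
\psi_w(s+t)-\psi_w(s)-\psi_w(t)\leq t-\psi_w(t)\leq\min\{t,w\}.
\]
The case $t\geq w$ is symmetric.
\end{proof}

\section{Sheared Unions of Metric Spaces}\label{S:shear}

Our construction is a variant of the twisted unions of \cite{JLS86,NR17}, in which two metrics on one set are joined by rungs of a fixed length. Here the set has an extra lattice factor, over which we can average.

\begin{definition}\label{D:shear}
Let $(A,d_A)$ be a metric space and $q\in[1,\infty)$. Suppose that $F:A\to\Z^n$ and $w>0$ satisfy
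\begin{equation}\label{E:coarse}
|F(a)-F(b)|_q\leq d_A(a,b)+w\qquad(a,b\in A).
\end{equation}
For $i=0,1$, define a metric on $S:=A\times\Z^n$ by
\[
d_i\big((a,y),(b,z)\big):=d_A(a,b)+\big|y-z+i(F(a)-F(b))\big|_q.
\]
The \emph{sheared union} $M=M(A,F,w)$ is the set $S\times\{0,1\}$, equipped with the largest pseudometric $d$ such that
\[
d((s,i),(s',i))\leq d_i(s,s')\quad\text{and}\quad d((s,0),(s,1))\leq w
\]
for all $s,s'\in S$ and $i=0,1$. We call $S\times\{i\}$ the \emph{$i$-th sheet}, and we call the pairs $\{(s,0),(s,1)\}$ \emph{rungs}.
\end{definition}

Equivalently, $d$ is the infimum of the lengths of chains whose steps are rungs or lie within a sheet. The map $(a,y)\mapsto(a,y+F(a))$ is an isometry from $(S,d_1)$ onto $(S,d_0)$.

\begin{lemma}\label{L:sheets}
For $s,s'\in S$ and $i,i'\in\{0,1\}$, we have
\[
d((s,i),(s',i'))\geq\max\big\{\tfrac12d_i(s,s'),\ w|i-i'|\big\}.
\]
In particular, $d$ is a metric, and $\frac12d_i\leq d\leq d_i$ on the $i$-th sheet.
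\end{lemma}

\begin{proof}
A chain between different sheets contains a rung, which gives the second lower bound. For the first, \eqref{E:coarse} implies $d_i\leq2d_{1-i}+w$. Take a chain that starts at $(s,i)$ and merge consecutive steps in the same sheet. Each step in sheet $1-i$ is then immediately preceded by a rung. The $d_i$-distance covered by that step is at most twice the combined length of the step and the rung. Summing along the chain completes the proof.
\end{proof}

The next proposition is the only way in which we use an embedding of $M$. Linearizing a Lipschitz map by averaging over translations goes back to Lindenstrauss \cite{Lin64}. The lower bound for the averaged derivative follows the idea behind Bourgain's discretization theorem \cite{Bou87}, in the form used in \cite{GNS12}.

\begin{proposition}\label{P:linearization}
Suppose $M(A,F,w)$ embeds into a Banach space $Z$ with distortion at most $D$. For every nonempty finite set $A'\subset A$, there exist a linear map $T:\R^n\to Z$ and a map $H:A'\to Z$ such that
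\begin{enumerate}[(i)]
\item $\frac1n\sum_{j=1}^n\|Te_j\|\geq\frac14$,
\item $\|H(a)-H(b)\|\leq2D\,d_A(a,b)$ for all $a,b\in A'$, and
\item $\|H(a)-TF(a)\|\leq Dw+1$ for all $a\in A'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Phi$ satisfy \eqref{E:distortion}, and fix $a_0\in A'$. For an integer $N$ to be chosen below, set
\[
\Psi_i(a,y):=N^{-n}\sum_{z\in[N]^n}\Phi(a,y+z,i).
\]
For each $y\in\Z^n$, define a linear map $T_y:\R^n\to Z$ and a map $H_y:A'\to Z$ by
\begin{align*}
T_ye_j&:=\Psi_0(a_0,y+e_j)-\Psi_0(a_0,y),\\
H_y(a)&:=\Psi_0(a,y)-\Psi_1(a,y-F(a)).
\end{align*}
For any fixed $y'\in\Z^n$, the maps $a\mapsto(a,y',0)$ and $a\mapsto(a,y'-F(a),1)$ are $1$-Lipschitz from $A$ to $M$. Hence every $H_y$ satisfies (ii).

To prove (iii), fix $a\in A'$ and $v\in\Z^n$. The function
\[
z\mapsto\Phi(a,z+v,0)-\Phi(a_0,z,0)
\]
is bounded in norm by $D(d_A(a,a_0)+|v|_q)$. Comparing its averages over $y+[N]^n$ and $y+e_j+[N]^n$, we get
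\[
\big\|\Psi_0(a,y+v+e_j)-\Psi_0(a,y+v)-T_ye_j\big\|\leq\frac{2D}{N}\big(d_A(a,a_0)+|v|_q\big).
\]
Sum this estimate along a fixed lattice path from $v=-F(a)$ to $v=0$. Since $A'$ is finite, we can fix $N$ so large that
\[
\big\|\Psi_0(a,y)-\Psi_0(a,y-F(a))-T_yF(a)\big\|\leq1
\]
for all $a\in A'$ and $y\in\Z^n$. The rungs give $\|\Psi_0-\Psi_1\|\leq Dw$ everywhere. Thus every pair $(T_y,H_y)$ satisfies (iii).

It remains to choose $y$. We have $\|\Psi_0(a_0,y)-\Phi(a_0,y,0)\|\leq DnN$ for all $y$. Let $R\geq8DnN$ be an integer. By Lemma \ref{L:sheets},
\begin{align*}
\sum_{t=0}^{R-1}\|T_{y+te_j}e_j\|&\geq\|\Psi_0(a_0,y+Re_j)-\Psi_0(a_0,y)\|\\
&\geq\frac R2-2DnN\geq\frac R4.
\end{align*}
The cube $[R]^n$ is a disjoint union of segments of $R$ points parallel to $e_j$. Therefore, for every $j$, the average of $\|T_ye_j\|$ over $y\in[R]^n$ is at least $1/4$. Averaging over $j$ as well, we find $y$ such that $T_y$ satisfies (i).
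\end{proof}

It will be important that the bound in (iii) does not depend on $A'$. We close this section by assembling countably many sheared unions into one space.

\begin{lemma}\label{L:wedge}
Let $1\leq p<\infty$, and let $\{M_l\}$ be a countable family of countable sheared unions whose spaces $(S,d_0)$ embed into $L^p$ with uniformly bounded distortion. For each $l$, let $\rho_l$ be a metric on $M_l$ with $d\leq\rho_l\leq24d$. Then there is a countable metric space $X=X_0\cup X_1$ that contains every $(M_l,\rho_l)$ isometrically, such that $X_0$ and $X_1$ embed into $L^p$. If every $\rho_l$ has negative type, then so does $X$.
\end{lemma}

\begin{proof}
Choose base points $o_l=(s_l,0)\in M_l$ and identify them. For $l\neq l'$, let the distance from $x\in M_l$ to $x'\in M_{l'}$ be $\rho_l(x,o_l)+\rho_{l'}(o_{l'},x')$. Call the resulting space $X$, and let $X_i$ be the union of the $i$-th sheets.

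Write $w_l$ for the rung length of $M_l$. By Lemma \ref{L:sheets}, the distance $\rho_l((s,i),o_l)$ is comparable, with absolute constants, to $d_i(s,s_l)+iw_l$. For each $l$, choose an embedding $\varphi_{l,i}$ of the corresponding space $(S,d_i)$ into $L^p$ that vanishes at $s_l$ and satisfies \eqref{E:distortion} with a constant independent of $l$. Send $(s,i)\in M_l$ to the vector $(\varphi_{l,i}(s),iw_l)$ in the $l$-th summand of the $\ell^p$-sum of copies of $L^p\oplus_p\R$. This embeds $X_i$ into a space isometric to a subspace of $L^p$.

Finally, suppose $\rho_l(x,x')=\|g_l(x)-g_l(x')\|^2$ for Hilbert space valued maps $g_l$. We may assume that $g_l(o_l)=0$ and that the $g_l$ take values in mutually orthogonal subspaces. Together they represent the metric of $X$.
\end{proof}

\section{Embeddings of Unions of Subsets of $L^p$}\label{S:unions}

\subsection{Proof of Theorem \ref{T:Lp}}

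We take $F$ to be the identity map between two $\ell^p$ metrics on the cube. Naor \cite{Nao01} used the closely related Mazur map to obstruct Lipschitz extension into $L^q$ for $q>2$. We use $K$-convexity to reach all targets of nontrivial type.

\begin{proof}
Put $s:=\min\{p,2\}$ and $q:=\max\{p,2\}$, so that $s<q$. For integers $k\geq2$ and $n\geq1$, let
\[
A:=\{\pm1\}^n,\qquad d_A(a,b):=\frac1k|a-b|_s,\qquad F(a):=a.
\]
If $a$ and $b$ differ in $t$ coordinates, then $|F(a)-F(b)|_q=2t^{1/q}$ and $d_A(a,b)=2t^{1/s}/k$. Hence \eqref{E:coarse} holds with
\[
w_k:=\sup_{t\geq0}\,2\big(t^{1/q}-t^{1/s}/k\big)\in(0,\infty),
\]
which does not depend on $n$. Let $M_{k,n}:=M(A,F,w_k)$. The space $(S,d_0)$ is isometric to a subset of $\ell^s\oplus_1\ell^q$, and so embeds into $L^p$ with distortion at most $2$. Let $X$ be obtained from the family $\{M_{k,n}\}$ by Lemma \ref{L:wedge}, with each metric left unchanged.

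Suppose $X$ embeds with distortion $D$ into a space $Z$ of nontrivial type. By Lemma \ref{L:facts}, $Z$ has some cotype $r<\infty$ with constant $C$, and is $K$-convex with constant $K$. Apply Proposition \ref{P:linearization} to $M_{k,n}$ with $A'=A$, and set $G:=H-TF$. Then
\[
Te_j=\widehat H(j)-\widehat G(j).
\]
Changing one coordinate of $a$ moves $H(a)$ by at most $4D/k$, so $\|\widehat H(j)\|\leq2D/k$. Since $\|G\|\leq Dw_k+1$ everywhere, \eqref{E:cotype} and Lemma \ref{L:facts}(ii) give
\[
\frac14\leq\frac1n\sum_{j=1}^n\|Te_j\|\leq\frac{2D}{k}+CK(Dw_k+1)\,n^{-1/r}.
\]
Letting $n\to\infty$ yields $D\geq k/8$. As $k$ is arbitrary, this is a contradiction.
\end{proof}

\subsection{An Operator on a Subspace of $\ell^1$}\label{s:operator}

The preceding argument is not available when $Z$ only has finite cotype. For Theorem \ref{T:L1} we use a linear map $F$, together with two families of linear relations. The first family will force certain signed sums in $Z$ to be small. The second will force the summands to be large.

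Fix an integer $k\geq2$, and let $\Omega:=[k]^k$. Let $\R^m$ be the space with standard basis
\[
\{x_{\omega,j}:\omega\in\Omega,\ j\in[k]\}\cup\{x_{\omega,\xi}:\omega\in\Omega,\ \xi\in\{\pm1\}^k\}.
\]
Let $n:=k^2$, and index the standard basis of $\R^n$ as $\{e_{j,l}:j,l\in[k]\}$. Define a linear map $F:\R^m\to\R^n$ by
\[
Fx_{\omega,j}:=e_{j,\omega_j},\qquad Fx_{\omega,\xi}:=\sum_{j=1}^k\xi_je_{j,\omega_j}.
\]
Let $\mathcal V\subset\Z^m$ consist of the vectors
\[
v_{\omega,\xi}:=x_{\omega,\xi}-\sum_{j=1}^k\xi_jx_{\omega,j}\qquad\text{and}\qquad v_{j,l}:=\sum_{\omega:\,\omega_j=l}x_{\omega,j},
\]
and let $E$ be their linear span. We have $F(\Z^m)\subset\Z^n$ and
\begin{equation}\label{E:values}
Fv_{\omega,\xi}=0,\qquad Fv_{j,l}=k^{k-1}e_{j,l}.
\end{equation}

The following estimate is a simple instance of the averaging inequalities studied by Kwapie\'n and Sch\"utt \cite{KS85}.

\begin{lemma}\label{L:operator}
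We have $|Fx|_2\leq\sqrt k\,|x|_1$ for all $x\in\R^m$, and $|Fx|_2\leq2|x|_1$ for all $x\in E$.
\end{lemma}

\begin{proof}
The first bound holds on basis vectors, hence everywhere. For the second, write
\[
x=\sum_{\omega,\xi}c_{\omega,\xi}v_{\omega,\xi}+\sum_{j,l}t_{j,l}v_{j,l},
\]
so that $Fx=k^{k-1}t$. The coefficient of $x_{\omega,\xi}$ in $x$ is $c_{\omega,\xi}$, and the coefficient of $x_{\omega,j}$ is $t_{j,\omega_j}-\sum_\xi\xi_jc_{\omega,\xi}$. By the triangle inequality,
\[
|x|_1\geq\sum_{\omega\in\Omega}\max_j|t_{j,\omega_j}|=k^k\,\E\max_j|t_{j,\omega_j}|,
\]
where $\omega$ is uniformly distributed on $\Omega$.

For $\lambda>0$, let $\nu(\lambda)\in\{0,\dots,k^2\}$ be the number of pairs $(j,l)$ with $|t_{j,l}|>\lambda$. The coordinates of $\omega$ are independent, so
\[
\mathbb P\Big(\max_j|t_{j,\omega_j}|>\lambda\Big)\geq1-e^{-\nu(\lambda)/k}\geq\frac12\min\Big\{1,\frac{\nu(\lambda)}k\Big\}\geq\frac{\sqrt{\nu(\lambda)}}{2k}.
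\]
The vector $(|t_{j,l}|)$ is the integral of the indicators of its level sets. Hence
\[
|t|_2\leq\int_0^\infty\sqrt{\nu(\lambda)}\,d\lambda\leq2k\,\E\max_j|t_{j,\omega_j}|\leq2k^{1-k}|x|_1.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{T:L1}}\label{s:L1}

We keep the notation of Section \ref{s:operator}. Set
\[
L:=\max_{v\in\mathcal V}|v|_1,\qquad N_0:=9L^2,\qquad R:=mN_0+L,
\]
and define
\[
A:=\{a\in\Z^m:\dist_{\ell^1}(a,E)\leq R\},\qquad d_A(a,b):=2|a-b|_1.
\]
If $a,b\in A$, then $a-b$ is within distance $2R$ of $E$. By Lemma \ref{L:operator}, condition \eqref{E:coarse} holds with $q=2$ whenever
\begin{equation}\label{E:w}
w\geq2R(2+\sqrt k).
\end{equation}
For such $w$, write $M_k(w):=M(A,F|_A,w)$. The space $(S,d_0)$ is isometric to a subset of $\ell^1\oplus_1\ell^2$, and hence of $L^1$.

\begin{proposition}\label{P:lower}
Suppose $Z$ has cotype $r<\infty$ with constant $C$. For every $w$ satisfying \eqref{E:w}, any embedding of $M_k(w)$ into $Z$ has distortion at least $k^{1/r}/(24C)$.
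\end{proposition}

\begin{proof}
Suppose there is an embedding with distortion $D$. Choose an integer $N\geq18(Dw+1)/D$. Consider the random lattice point
\[
a:=b+\sum_{v\in\mathcal V}t_vv,
\]
where $b$ is uniform on $[N_0]^m$, each $t_v$ is uniform on $[N]$, and all of these are independent. Let $A'$ be the set of lattice points within $\ell^1$ distance $L$ of some possible value of $a$. This is a finite subset of $A$, by the choice of $R$. Let $T$ and $H$ be given by Proposition \ref{P:linearization}.

For a basis vector $x$ of $\R^m$, put $h_x(c):=H(c+x)-H(c)$ whenever $c,c+x\in A'$. Then $\|h_x\|\leq4D$. Define a linear map $U:\R^m\to Z$ on basis vectors by $Ux:=\E\,h_x(a)$, so that $\|Ux\|\leq4D$ for each basis vector $x$. We claim that
\begin{equation}\label{E:relations}
\|Uv-TFv\|\leq D\qquad(v\in\mathcal V).
\end{equation}

To see this, join $0$ to $v$ by a lattice path with at most $L$ steps. Each step has endpoints $c$ and $c+x$, where $x$ is a basis vector and $|c|_1\leq L$. The laws of $a+c$ and $a$ differ by at most $L/N_0$ in total variation, since this holds for $b+c$ and $b$. Hence $\|\E\,h_x(a+c)-Ux\|\leq8DL/N_0$. Summing along the path with the appropriate signs gives
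\[
\big\|\E[H(a+v)-H(a)]-Uv\big\|\leq\frac{8DL^2}{N_0}=\frac{8D}9.
\]
On the other hand, the laws of $a+v$ and $a$ differ by at most $1/N$ in total variation, since this holds for $t_v+1$ and $t_v$. The map $H-TF$ is bounded by $Dw+1$ on $A'$, and $F$ is linear. Therefore
\[
\big\|\E[H(a+v)-H(a)]-TFv\big\|\leq\frac{2(Dw+1)}N\leq\frac D9.
\]
This proves \eqref{E:relations}.

Write $z_{\omega,j}:=Ux_{\omega,j}$. Applying \eqref{E:values} and \eqref{E:relations} to $v_{\omega,\xi}$, we obtain
\[
\Big\|\sum_{j=1}^k\xi_jz_{\omega,j}\Big\|\leq\|Ux_{\omega,\xi}\|+D\leq5D
\]
for all $\omega$ and $\xi$. By \eqref{E:cotype}, it follows that $\sum_j\|z_{\omega,j}\|\leq5CDk^{1-1/r}$ for each $\omega$. Applying \eqref{E:values} and \eqref{E:relations} to $v_{j,l}$, we obtain
\[
k^{k-1}\|Te_{j,l}\|\leq D+\sum_{\omega:\,\omega_j=l}\|z_{\omega,j}\|.
\]
We sum this over all $j,l\in[k]$ and use Proposition \ref{P:linearization}(i):
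\[
\frac{k^{k+1}}4\leq k^2D+5CDk^{k+1-1/r}\leq6CDk^{k+1-1/r}.
\]
Thus $D\geq k^{1/r}/(24C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:L1}]
For each $k\geq2$, choose $w_k$ satisfying \eqref{E:w}. Apply Lemma \ref{L:wedge} to the spaces $M_k(w_k)$, with $p=1$. By Proposition \ref{P:lower}, the resulting space embeds into no Banach space of finite cotype.
\end{proof}

\section{Metrics of Negative Type on Sheared Unions}\label{S:negative}

The bound in Proposition \ref{P:lower} does not depend on $w$, so we are free to make the rungs very long. At scales below $w$, the two sheets can then be treated separately. At scales above $w$, we need a single kernel that measures the lattice coordinate on both sheets. The next subsection supplies it.

\subsection{Norms Near a Euclidean Subspace}

Let $\mu$ be the multiple of $|\zeta|_2^{-n-1}\,d\zeta$ on $\R^n$ for which
\begin{equation}\label{E:levy}
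\int2\big(1-\cos\ip\zeta u\big)\,d\mu(\zeta)=|u|_2\qquad(u\in\R^n).
\end{equation}
Such a multiple exists because the integral is finite, rotation invariant, and homogeneous of degree one in $u$. For a real function $g\in L^2(\mu)$, define
\[
\mathcal Sg(u):=\int g(\zeta)\sin\ip\zeta u\,d\mu(\zeta).
\]
Since $\sin^2\leq2(1-\cos)$, the value $\mathcal Sg(u)$ is a continuous linear functional of $g$. For $t>0$, put $g_t(\zeta):=t^{-1}g(t\zeta)$. A change of variables gives
\begin{equation}\label{E:scaling}
\mathcal Sg_t(u)=\mathcal Sg(u/t),\qquad\|g_t\|_{L^2(\mu)}^2=t^{-1}\|g\|_{L^2(\mu)}^2.
\end{equation}

\begin{lemma}\label{L:sine}
Let $\gamma:\R^n\to\R$ be odd and continuous. Suppose that $\gamma(t\theta)$ converges as $t\to\infty$, uniformly in $\theta\in\mathbb S^{n-1}$. Then for every $\eta>0$ there exists $g\in L^2(\mu)$ such that $|\gamma-\mathcal Sg|\leq\eta$ on $\R^n$.
\end{lemma}

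\begin{proof}
Choose a smooth function $\beta$ on the sphere within $\eta/3$ of the radial limit of $\gamma$. Choose a smooth function $\chi$ on $\R^n$ that vanishes near $0$ and equals $1$ outside a ball. The function $\gamma(u)-\chi(u)\beta(u/|u|_2)$ is continuous and is bounded by $\eta/2$ outside a ball. It is therefore within $\eta$ of a smooth function with compact support. Adding back $\chi(u)\beta(u/|u|_2)$ and taking the odd part, we obtain a smooth odd function $\gamma_1$ such that $|\gamma-\gamma_1|\leq\eta$, and $\gamma_1(u)=\gamma_1(u/2)$ whenever $|u|_2$ is large.

The function $h(u):=\gamma_1(u)-\gamma_1(u/2)$ is smooth, odd, and compactly supported. By Fourier inversion, $h(u)=\int\phi(\zeta)\sin\ip\zeta u\,d\zeta$ for some real Schwartz function $\phi$. Thus $h=\mathcal Sf$, where $f$ is a constant multiple of $\phi(\zeta)|\zeta|_2^{n+1}$ and belongs to $L^2(\mu)$. By \eqref{E:scaling}, the series $g:=\sum_{j\geq0}f_{2^j}$ converges in $L^2(\mu)$. Since $\gamma_1(0)=0$,
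\[
\mathcal Sg(u)=\sum_{j\geq0}h(2^{-j}u)=\gamma_1(u).\qedhere
\]
\end{proof}

Let $Q$ be a finite-dimensional normed space, and let $\alpha:\mathbb S^{n-1}\to Q^*$ be odd and continuous. The formula
\[
\|(u,f)\|_\alpha:=\max_{\theta\in\mathbb S^{n-1}}\big(\ip\theta u+\ip{\alpha(\theta)}f\big)
\]
defines a seminorm on $\R^n\times Q$ that is Euclidean on $\R^n\times\{0\}$. It need not be negative definite. The next lemma shows that it becomes nearly so on a bounded neighborhood of $\R^n\times\{0\}$, once small distances are suppressed.

\begin{lemma}\label{L:slab}
Let $P\subset Q$ be bounded and let $\eps>0$. For every sufficiently large $w$, there is a negative definite kernel $\kappa$ on $\R^n\times P$ such that
\[
\Big|\kappa\big((u,f),(u',f')\big)-\psi_w\big(\|(u-u',f-f')\|_\alpha\big)-\eps|u-u'|_2\Big|\leq1
\]
for all $u,u'\in\R^n$ and $f,f'\in P$.
\end{lemma}

\begin{proof}
For $u\neq0$, write $\bar u:=u/|u|_2$. Define an odd continuous map $\gamma:\R^n\to Q^*$ by
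\[
\gamma(u):=\frac{|u|_2}{\sqrt{1+|u|_2^2}}\,\alpha(\bar u),\qquad\gamma(0):=0.
\]
Then $\gamma(u/w)=\psi_w'(|u|_2)\alpha(\bar u)$. We first show that, as $w\to\infty$,
\begin{equation}\label{E:expansion}
\psi_w(\|(u,f)\|_\alpha)=\psi_w(|u|_2)+\ip{\gamma(u/w)}f+o(1),
\end{equation}
uniformly in $u\in\R^n$ and $f\in P-P$.

Let $B$ be the supremum of $|\ip{\alpha(\theta)}f|$ over $\theta\in\mathbb S^{n-1}$ and $f\in P-P$. Put $\Delta:=\|(u,f)\|_\alpha-|u|_2$, so that $|\Delta|\leq B$. By Taylor's theorem,
\[
\big|\psi_w(\|(u,f)\|_\alpha)-\psi_w(|u|_2)-\psi_w'(|u|_2)\Delta\big|\leq B^2/w.
\]
If $|u|_2\leq\sqrt w$, then $\psi_w'(|u|_2)\leq w^{-1/2}$, and \eqref{E:expansion} follows. Suppose that $|u|_2>\sqrt w$, and let $\theta$ attain the maximum defining $\|(u,f)\|_\alpha$. Then $\ip\theta{\bar u}\geq1-2B/\sqrt w$, and
\[
\ip{\alpha(\bar u)}f\leq\Delta\leq\ip{\alpha(\theta)}f.
\]
Since $\alpha$ is uniformly continuous, $\Delta=\ip{\alpha(\bar u)}f+o(1)$. This proves \eqref{E:expansion}.

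Next, apply Lemma \ref{L:sine} to the coordinates of $\gamma/(2\eps)$. We obtain $g\in L^2(\mu;Q^*)$, independent of $w$, such that by \eqref{E:scaling}
\begin{equation}\label{E:correction}
\Big|\ip{\gamma(u/w)}f-2\eps\int\ip{g_w(\zeta)}f\sin\ip\zeta u\,d\mu(\zeta)\Big|\leq\frac12
\end{equation}
for all $w>0$, $u\in\R^n$, and $f\in P-P$. Define $G:\R^n\times P\to L^2(\mu;\mathbb C)$ by
\[
G(u,f)(\zeta):=e^{\mathrm i\ip\zeta u}\big(1+\mathrm i\ip{g_w(\zeta)}f\big)-1.
\]
For real numbers $t,b,b'$, we have the identity
\[
\big|e^{\mathrm it}(1+\mathrm ib)-(1+\mathrm ib')\big|^2=2(1-\cos t)+2(b-b')\sin t+|e^{\mathrm it}b-b'|^2.
\]
Take $t=\ip\zeta{u-u'}$, $b=\ip{g_w(\zeta)}f$, and $b'=\ip{g_w(\zeta)}{f'}$, and integrate against $\eps\mu$. By \eqref{E:scaling}, the last term contributes $O(1/w)$, uniformly in the two points. Hence \eqref{E:levy} and \eqref{E:correction} show that $\eps\|G(u,f)-G(u',f')\|^2$ differs from
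\[
\eps|u-u'|_2+\ip{\gamma((u-u')/w)}{f-f'}
\]
by at most $\frac12+O(1/w)$. The kernel
\[
\kappa\big((u,f),(u',f')\big):=\psi_w(|u-u'|_2)+\eps\|G(u,f)-G(u',f')\|^2
\]
is negative definite by Lemma \ref{L:psi}. By \eqref{E:expansion}, it satisfies the required estimate when $w$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{T:negative}}

We return to the notation of Sections \ref{s:operator} and \ref{s:L1}.

\begin{proposition}\label{P:negative}
For each $k\geq2$ and all sufficiently large $w$, there is a metric $\rho$ of negative type on $M_k(w)$ such that $d\leq\rho\leq24d$.
\end{proposition}

\begin{proof}
Let $Q:=(\R^m,|\cdot|_1)/E$, and identify $Q^*$ with the functionals that vanish on $E$. The image $P$ of $A$ in $Q$ is bounded and contains $0$. Write $[a]$ for the class of $a$ in $Q$.

\medskip
\noindent\emph{Step 1: a pseudometric that measures the lattice coordinate.}
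We claim that there is an odd continuous map $\alpha:\mathbb S^{n-1}\to Q^*$ such that
\begin{equation}\label{E:alpha}
\big|\ip\theta{Fv}-\ip{\alpha(\theta)}{[v]}\big|\leq4|v|_1\qquad(\theta\in\mathbb S^{n-1},\ v\in\R^m).
\end{equation}
For a single $\theta$, Lemma \ref{L:operator} and the Hahn--Banach theorem give an element of $Q^*$ satisfying this inequality with $2$ in place of $4$. The same element satisfies \eqref{E:alpha} for all nearby $\theta$. The condition is convex in $\alpha(\theta)$, so a partition of unity gives a continuous choice. Replacing it by $\frac12(\alpha(\theta)-\alpha(-\theta))$ makes it odd and preserves \eqref{E:alpha}.

Below, $x=(a,y,i)$ and $x'=(a',y',i')$ denote points of $M_k(w)$. Define
\[
\pi(x):=(y,i[a])\in\R^n\times P,\qquad\delta(x,x'):=\|\pi(x)-\pi(x')\|_\alpha.
\]
On sheet $0$ we have $\delta=|y-y'|_2\leq d_0$. On sheet $1$, \eqref{E:alpha} gives
\[
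\delta(x,x')\leq|y-y'+F(a-a')|_2+4|a-a'|_1\leq2d_1.
\]
Let $\eps:=k^{-1/2}$. By the first bound in Lemma \ref{L:operator}, we have $\eps|y-y'|_2\leq d_i$ on sheet $i$, for $i=0,1$.

The difference between $\delta(x,x')$ and $|y-y'|_2$ is bounded independently of $x$, $x'$, and $w$. We take $w$ so large that \eqref{E:w} holds, that Lemma \ref{L:slab} provides a kernel $\kappa$, and that
\begin{equation}\label{E:delta}
\big|\delta(x,x')-|y-y'|_2\big|\leq w\qquad(x,x'\in M_k(w)).
\end{equation}

\medskip
\noindent\emph{Step 2: the triangle inequality.}
Let $J(x,x'):=e^{-d_i/w}$ when both points lie in sheet $i$, and $J(x,x'):=0$ otherwise. Each $d_i$ is negative definite. By Schoenberg's theorem, $J$ is a Gram kernel of unit vectors, with the two sheets placed in orthogonal subspaces. Thus $\tau:=w(1-J)$ is negative definite. It equals $w$ between different sheets, and on sheet $i$ it satisfies
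\begin{equation}\label{E:tau}
\tfrac12\min\{d_i,w\}\leq\tau\leq d_i.
\end{equation}
Since $\delta\leq2d_i$ on sheet $i$, it follows that $\min\{\delta,w\}\leq4\tau$ everywhere.

For any third point $x''$, we have $J(x,x')\geq J(x,x'')J(x'',x')$. Equivalently,
\[
\tau(x,x')\leq\tau(x,x'')+\tau(x'',x')-\frac{\tau(x,x'')\,\tau(x'',x')}w.
\]
On the other hand, \eqref{E:defect} and the triangle inequality for $\delta$ give
\[
\psi_w(\delta(x,x'))\leq\psi_w(\delta(x,x''))+\psi_w(\delta(x'',x'))+\frac{16\,\tau(x,x'')\,\tau(x'',x')}w.
\]
Therefore
\[
\rho_0(x,x'):=d_A(a,a')+16\tau(x,x')+\psi_w(\delta(x,x'))+\eps|y-y'|_2
\]
satisfies the triangle inequality.

We now replace the last two terms by $\kappa$, and add a multiple of the discrete metric to absorb the error. (A similar repair is used for semidefinite relaxations in \cite{RS09}.) Define
\[
\rho(x,x'):=d_A(a,a')+16\tau(x,x')+\kappa(\pi(x),\pi(x'))+3\cdot\mathbf 1_{\{x\neq x'\}}.
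\]
This is a sum of negative definite kernels. By Lemma \ref{L:slab}, we have $\rho_0+2\leq\rho\leq\rho_0+4$ on pairs of distinct points. For three distinct points, it follows that
\[
\rho(x,x')\leq\rho_0(x,x'')+\rho_0(x'',x')+4\leq\rho(x,x'')+\rho(x'',x').
\]
Hence $\rho$ is a metric of negative type.

\medskip
\noindent\emph{Step 3: comparison with $d$.}
Distinct points of sheet $i$ satisfy $d_i\geq1$. On this sheet we therefore have
\[
\rho\leq\rho_0+4\leq(1+16+2+1+4)\,d_i=24d_i.
\]
On a rung, \eqref{E:delta} gives $\rho\leq16w+w+4\leq24w$. By the maximality of $d$ in Definition \ref{D:shear}, we conclude that $\rho\leq24d$.

For the lower bound, suppose first that $\tau(x,x')<w/2$. Then both points lie in the same sheet $i$, and \eqref{E:tau} gives $d\leq d_i\leq2\tau\leq\rho$. Suppose next that $\tau(x,x')\geq w/2$. Passing through sheet $0$ and using \eqref{E:delta}, we get
\begin{align*}
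d(x,x')&\leq2w+d_A(a,a')+|y-y'|_2\\
&\leq4w+d_A(a,a')+\psi_w(\delta(x,x'))\leq\rho_0(x,x')\leq\rho(x,x').\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:negative}]
For each $k\geq2$, choose $w_k$ and a metric $\rho_k$ on $M_k(w_k)$ by Proposition \ref{P:negative}. Lemma \ref{L:wedge} gives a countable space $X$ of negative type that contains every $(M_k(w_k),\rho_k)$ and is a union of two $L^1$-embeddable subsets. Suppose $X$ embeds with distortion $D$ into a space of cotype $r<\infty$ with constant $C$. Then $(M_k(w_k),d)$ embeds with distortion at most $24D$. Proposition \ref{P:lower} gives $k^{1/r}\leq24^2CD$ for every $k$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:characterization}]
Every finite metric space is isometric to a subset of some $\ell^\infty_n$. Hence (i) implies (ii) and (iii), by Lemma \ref{L:facts}(i).

Conversely, assume (ii) or (iii). Then the finite subsets of the space $X$ from Theorem \ref{T:negative} embed into $Z$ with uniformly bounded distortion. Exhaust $X$ by finite sets containing a fixed point, and normalize their embeddings to vanish at that point. Their ultralimit embeds $X$ into an ultrapower of $Z$. An ultrapower satisfies the same cotype inequalities as $Z$, so Theorem \ref{T:negative} implies (i).
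\end{proof}

\end{document}
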